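\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsthm,amsfonts}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cM}{\mathcal M}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\bC}{\mathbf C}
\newcommand{\eps}{\varepsilon}
\newcommand{\de}{\partial}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Res}{Res}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Minimal surfaces with the area growth of two planes]{Classification of minimal surfaces in $\mathbb R^3$ with the area growth of two planes}
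\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Meeks and Wolf proved that a connected properly immersed minimal surface in $\RR^3$ with area growth constant less than $3\pi$ and infinite symmetry group is a plane, a catenoid or a singly periodic Scherk surface. They conjectured that the hypothesis of symmetry is unnecessary. We prove this conjecture. One step of the proof uses a blow-up argument similar to one of Ding and Zhang.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The \emph{area growth constant} of a properly immersed minimal surface $M$ in $\RR^3$ is the limit of $R^{-2}\area(M\cap B_R)$ as $R\to\infty$. It equals $\pi$ for a plane and $2\pi$ for a catenoid. It also equals $2\pi$ for the singly periodic surfaces of Scherk, which desingularize two planes meeting at an arbitrary angle.

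Schoen \cite{Schoen} showed that the catenoid is the only connected complete minimal surface with finite total curvature and two embedded ends. Meeks and Rosenberg \cite{MR} characterized Scherk's surfaces among the singly periodic surfaces whose quotient has genus zero and four ends of Scherk type. Meeks and Wolf \cite{MW} removed the restriction on the genus. They proved that planes, catenoids and Scherk's surfaces are the only connected examples with area growth constant less than $3\pi$ and infinite symmetry group.

The \emph{Scherk uniqueness conjecture} \cite{MW,MP} asserts that the same is true with no symmetry. In that generality the genus may be infinite, the curvature may be unbounded, and no asymptotic expansion is available. To our knowledge, even the uniqueness of the tangent cone at infinity was known only under additional hypotheses; see Gallagher \cite{Gallagher}.

We prove the conjecture.

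\begin{theo}\label{theo.main}
Let $M$ be a connected, properly immersed minimal surface in $\RR^3$ with
\[
\lim_{R\to\infty}\frac{\area(M\cap B_R)}{R^2}<3\pi .
\]
Then $M$ is a plane, a catenoid or a singly periodic Scherk surface.
\end{theo}

Costa's surface shows that the constant $3\pi$ is sharp. The proof does not use the results of \cite{Schoen,MR,MW}.

One step of our proof parallels the blow-up argument of Ding and Zhang \cite[Theorem 4.4]{DZ}, which builds on Chodosh, Ketover and Maximo \cite{CKM}. Near a point of concentration, they rescale at the smallest radius above which a scale invariant estimate holds. They allow the limit at that radius to be non-flat, and an annular lemma shows that nothing happens at the intermediate scales. We use a similar scheme in Lemma \ref{lemm.local}, with Proposition \ref{prop.drift} controlling the intermediate scales. Their induction on total curvature is not available here. Instead we show that a non-flat limit either uses up a definite amount of an energy measuring asymmetry, or has a plane of symmetry. This lets us prove that $M$ is symmetric without knowing its blow-up limits.

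The symmetric surfaces are then classified by complex analysis. The main new tool there is a convexity property of conformal maps onto comb domains, Proposition \ref{prop.convex}.

\subsection{Outline of the paper}
\begin{itemize}
\item In \S\ref{sec.pre}, we describe the limits of minimal surfaces whose area ratios are at most two.
\item In \S\ref{sec.geo}, we show that a transverse pair of planes approximating such a surface cannot change from one scale to another.
\item In \S\ref{sec.sym}, we find the planes of symmetry.
\item In \S\ref{sec.cat} and \S\ref{sec.scherk}, we classify the symmetric surfaces and prove Theorem \ref{theo.main}. The appendices contain the convexity results used in \S\ref{sec.scherk}.
\end{itemize}

\section{Notation and Preliminaries}\label{sec.pre}

\subsection{Definitions and basic notation}
Balls in $\RR^3$ are written $B_r(p)$ and discs in $\RR^2=\CC$ are written $D_r(x)$; the center is omitted if it is the origin. The upper half-plane is $\HH$. We write $X$ for the position vector, $N$ for a unit normal and $A$ for the second fundamental form. Put $\Theta_M(p,r)=\area(M\cap B_r(p))/\pi r^2$. The monotonicity formula reads
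\begin{equation}\label{eq.mono}
\Theta_M(0,R)-\Theta_M(0,r)=\frac1\pi\int_{M\cap B_R\setminus B_r}\frac{(X\cdot N)^2}{|X|^4}.
\end{equation}

Let $\cM$ be the set of properly embedded minimal surfaces in $\RR^3$ with $\Theta_M(p,r)\le2$ for all $p$ and $r$. Convergence means convergence of varifolds, which implies local Hausdorff convergence of the supports. The closure of $\cM$ is compact and metrizable, and ``$\eps$-close'' refers to a fixed metric on it. We pass to subsequences without comment.

A \emph{pair} is the sum of two planes having a common point. It is either a \emph{double plane} or \emph{transverse}. The planes of a transverse pair meet along its \emph{axis}, at an \emph{angle} in $(0,\pi/2]$.

\subsection{Compactness}

\begin{lemm}\label{lemm.limit}
Let $V\ne0$ be a limit of properly immersed minimal surfaces $M_j$.
\begin{enumerate}
\item If $V$ is a cone of density less than $3$, then $V$ is a plane or a pair.
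\item If $M_j\in\cM$, then either $V$ is a pair, or $V\in\cM$ and the convergence is smooth with multiplicity one. A surface in $\cM$ is a plane, two parallel planes, or connected and non-flat.
\item If $M_j\in\cM$ and $\Theta_{M_j}(0,1)\to2$, then $V$ is a pair of planes through $0$.
\end{enumerate}
\end{lemm}

\begin{proof}
(1) The link of $V$ is a stationary integral $1$-varifold, hence a geodesic net \cite{AA}. By White's theorem \cite{White}, a limit of stationary integral varifolds which are cycles mod $2$ is a cycle mod $2$. So each vertex has even degree, counted with multiplicity. The degree is less than $6$ by monotonicity. Four unit vectors in a plane with sum zero split into two opposite couples. Hence the net is a sum of great circles, and there are at most two.

(2) By (1), every point of $V$ has density $1$ or $2$. If some point has density $2$, then $V$ is a cone by \eqref{eq.mono}. Otherwise Allard's regularity theorem \cite{Allard} applies at every point. By (1) again, a non-flat component has density $2$ at infinity, so it is the only component.

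(3) By \eqref{eq.mono}, $V$ is conical outside $B_1$, and hence flat there. Now apply (2).
\end{proof}

If $M\in\cM$ is close to a transverse pair, then inside a large ball and outside a thin tube about the axis, $M$ consists of four graphs of small $C^2$ norm. We call them the \emph{wings}.

\section{Geometry of Minimal Surfaces near Two Transverse Planes}\label{sec.geo}

The next lemma is an inequality of \L ojasiewicz type, and we use it as in Simon \cite{Simon83}. It requires no information on $M$ near the axis.

\begin{lemm}\label{lemm.loj}
For $\alpha>0$ there are $\eps,C>0$ with the following property. Let $M\in\cM$ be $\eps$-close to a pair $\bC$ of planes through $0$ with angle at least $\alpha$, and let $P=\int_{M\cap B_4\setminus B_{1/4}}(X\cdot N)^2$. Then
\begin{enumerate}
\item $|A|\le C\sqrt P$ at the points of $M\cap B_3\setminus B_{1/2}$ at distance at least $1/100$ from the axis;
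\item $2-\Theta_M(0,2)\le CP$.
\end{enumerate}
\end{lemm}

\begin{proof}
The function $X\cdot N$ is a Jacobi field, and $|\nabla(X\cdot N)|=|A||X^T|/\sqrt2$. So (1) follows from interior estimates on the wings.

We prove (2). The number $P$ is positive, because $M$ is embedded, and it is small with $\eps$. By the maximal inequality, there is a regular value $R\in(1,2)$ of $|X|$ such that
\begin{equation}\label{eq.shell}
\int_{M\cap\{||X|-R|<s\}}(X\cdot N)^2\le CPs\qquad(0<s\le1/2).
\end{equation}
Rescale so that $R=1$, and put $\gamma=M\cap\de B_1$. Then $\int_\gamma(X\cdot N)^2\le CP$.

\emph{Step 1: following the wings towards the axis.} Fix $\eta$ small and then $\Lambda$ large. Start from a point where the axis meets $\de B_1$. We claim that for each dyadic $s\in[\Lambda P,1/64]$ there is $p_s\in\de B_1$ such that $(M-p_s)/s$ is $\eta$-close to $\bC$, with $|p_{s/2}-p_s|\le s/10$.

This is clear for $s=1/64$. Suppose that it holds down to $s$. By \eqref{eq.shell} and interior estimates,
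\begin{equation}\label{eq.wing}
|X\cdot N|+s|A|\le C\sqrt{P/s}
\end{equation}
on the wings in $B_{10s}(p_s)$, at distance at least $s/100$ from the axis of $\bC+p_s$. The same is true at the preceding scales, and the wings at consecutive scales overlap. Summing, we see that the normals of the wings at scale $s$ differ from those of $\bC$ by at most $C\Lambda^{-1/2}+o(1)$, where $o(1)\to0$ with $\eps$. By Lemma \ref{lemm.limit}(2), a limit containing flat pieces parallel to both planes of $\bC$ is a translate of $\bC$. So if $\Lambda$ is large and $\eps$ is small, $(M-p_s)/s$ is as close as we wish to a small translate of $\bC$. Let $p_{s/2}$ be the nearby point where the corresponding axis meets $\de B_1$. This proves the claim.

Do this at both ends of the axis. We obtain points $p,q\in\de B_1$ and four disjoint arcs $\gamma_i\subset\gamma$ from $B_{CP}(p)$ to $B_{CP}(q)$. Let $N_i$ be the normal at the middle of $\gamma_i$, and let $s$ now denote the distance to $\{p,q\}$. By \eqref{eq.wing}, $|N-N_i|\le C\sqrt{P/s}$ on $\gamma_i$. Since $s^{-1/2}$ is integrable along $\gamma_i$, we get $|X\cdot N_i|\le C\sqrt P$ on $\gamma_i$. Thus $p$ and $q$ lie within $C\sqrt P$ of two transverse planes through $0$, and
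\begin{equation}\label{eq.antipodal}
|p+q|\le C\sqrt P .
\end{equation}

\emph{Step 2: the length of $\gamma$.} Let $e_i$ be the unit vector orthogonal to $p$ and $N_i$ which points towards $\gamma_i$. Let $\phi$ be the angular coordinate about $\RR N_i$ with $\phi(p)=0$ and $\phi(e_i)=\pi/2$. Then $\phi(q)=\pi-(p+q)\cdot e_i+O(P)$. The derivative of $\phi$ along $\gamma_i$ is $1+O(\sqrt{P/s})$, and it is at most $1+CP$. Therefore
\begin{equation}\label{eq.arcs}
|\gamma_i|\ge\pi-(p+q)\cdot e_i-CP,\qquad \int_{\gamma_i}X=2e_i+O(\sqrt P).
\end{equation}
The divergence theorem gives
\begin{equation}\label{eq.length}
4\pi\ge2\pi\Theta_M(0,1)=\int_\gamma|X^T|\ge|\gamma|-CP .
\end{equation}
So $\gamma\setminus\bigcup\gamma_i$ has length at most $C\sqrt P$. The conormal of $M\cap B_1$ has integral zero over $\gamma$, and it differs from $X$ by at most $2|X\cdot N|$. Hence $|\sum e_i|\le C\sqrt P$. Now \eqref{eq.antipodal} and \eqref{eq.arcs} give $|\gamma|\ge4\pi-CP$, and (2) follows from \eqref{eq.length} and monotonicity.
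\end{proof}

\begin{prop}\label{prop.drift}
Let $M_j\in\cM$ and $r_j\le r_j'$. Suppose that $M_j/r_j$ and $M_j/r_j'$ converge to pairs $\bC$ and $\bC'$ of planes through $0$. If one of the two is transverse, then $\bC=\bC'$.
\end{prop}

\begin{proof}
Put $\delta_j(r)=2-\Theta_{M_j}(0,r)$, so that $\delta_j(r_j/4)\to0$. By Lemma \ref{lemm.limit}(3), the limits at all intermediate scales are pairs. Let $2\alpha$ be the angle of the given transverse pair. Let $I_j\subset[r_j,r_j']$ be the maximal interval, starting at the corresponding end, on which $M_j/r$ satisfies the hypothesis of Lemma \ref{lemm.loj}. For $r\in I_j$, that lemma and \eqref{eq.mono} give
\[
\delta_j(4r)\le CP_j(r)\le C'\big(\delta_j(r/4)-\delta_j(4r)\big),
\]
where $P_j(r)$ is the quantity $P$ for $M_j/r$. So $\delta_j$ decays geometrically on $I_j$, and the sum of $\sqrt{P_j(r)}$ over the dyadic $r\in I_j$ tends to zero. By Lemma \ref{lemm.loj}(1), the normals of the wings change by $o(1)$ across $I_j$. Hence the limits at the two ends of $I_j$ agree, and $I_j=[r_j,r_j']$ by maximality.
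\end{proof}

In particular, for a non-flat $M\in\cM$, either all tangent cones at infinity are double planes, or the tangent cone at infinity is unique and transverse.

\section{Existence of Planes of Symmetry}\label{sec.sym}

Write $X=(x,x_3)$ with $x\in\RR^2$. Let $N'$ be the horizontal part of $N$, and put $T(p)=p/\sqrt{1+|p|^2}$.

\subsection{Chords}
Let $M\in\cM$ be non-flat. Consider a box $\overline D\times[-L,L]$, where $D$ is a disc, which meets $M$ only in $\{|x_3|<L/3\}$. Suppose that its top and bottom lie in the same component of $\RR^3\setminus M$. Let $W$ be the other component, and let $N$ point out of $W$. When we speak of the part of $M$ over a set, we mean the part in the box.

Since $M$ is analytic, the projection $\Sigma\subset D$ of $\{N_3=0\}$ is a finite union of points and analytic arcs. A \emph{chord} over $x\in D\setminus\Sigma$ is a component $(u_-,u_+)$ of $\{t\in(-L,L):(x,t)\in W\}$. Locally, $u_\pm$ solve the minimal surface equation. To each chord we attach
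\[
s=\tfrac12(u_++u_-),\qquad J=T(\nabla u_+)+T(\nabla u_-)=N'(\text{bottom})-N'(\text{top}).
\]
Then $\dv J=0$. Since $T$ is odd and is the gradient of a convex function with Hessian at most $1$,
\begin{equation}\label{eq.coercive}
|J|^2\le2J\cdot\nabla s .
\end{equation}
There may be several chords over a point, or none. We write $\sum$ for the sum over the chords above a point, $\osc_Us$ for the oscillation over all chords above $U$, and
\[
\cE(U)=\int_U\sum|J|^2\,dx .
\]
Note that $\sum J\,dx$ is the projection to $\RR^2$ of the measure $-N_3N'\,d\!\area$.

The following is an integral form of Alexandrov reflection. It is related to continuous Steiner symmetrization \cite{Brock} and to the comparison of minimal graphs in \cite{CK}.

\begin{lemm}\label{lemm.chord}
\begin{enumerate}
\item $\dv\sum J=0$ in $D$, in the sense of distributions.
\item $\int\varphi^2\sum|J|^2\,dx\le16(\osc_Ds)^2\int\sum|\nabla\varphi|^2\,dx$ for $\varphi\in C_c^\infty(D)$.
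\item If $U\Subset D$ is a Jordan domain and $O$ is a neighborhood of $\de U$, then $\osc_Us\le\osc_Os$.
\end{enumerate}
\end{lemm}

\begin{proof}
Let $f$ be Lipschitz and nondecreasing, and let $F=\sum f(s)J$. This vector field is bounded. Off $\Sigma$, its divergence $\sum J\cdot\nabla f(s)$ is integrable, because $M$ has locally finite area.

We compute the jump of $F$ across an arc of $\Sigma$, away from finitely many points. Endpoints which persist across the arc contribute nothing. The other changes can be made one at a time, and are of two kinds. First, a chord of length zero may appear; it has $J=0$. Second, a chord $(a,c)$ may split into $(a,b)$ and $(b,c)$. Let $n$ be the unit normal of the arc pointing to the side where it is split. Then $N(b)=n$, and the jump of $F\cdot n$ is
\[
\big(1-N(c)\cdot n\big)\Big(f(\tfrac{b+c}2)-f(\tfrac{a+c}2)\Big)+\big(1-N(a)\cdot n\big)\Big(f(\tfrac{a+c}2)-f(\tfrac{a+b}2)\Big)\ge0 .
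\]
So the singular part of $\dv F$ is nonnegative, and
\begin{equation}\label{eq.weak}
\int\sum J\cdot\nabla\big(\varphi f(s)\big)\,dx\le0\qquad(0\le\varphi\in C_c^\infty(D)).
\end{equation}
Taking $f=\pm1$ gives (1). Taking $f(s)=s-\inf s$ and $\varphi^2$ in place of $\varphi$ gives (2), by \eqref{eq.coercive}.

For (3) we may assume that there is a chord over $U$. Then there is one over $O$, since $M$ has no compact component. Let $\lambda=\sup_Os$ and $f=(s-\lambda)_+$. Take $\varphi=1$ on $U$, with support in $U\cup O$. By \eqref{eq.weak}, $J=0$ on the chords over $U$ with $s>\lambda$. If there is such a chord, then $s$ is a constant $c>\lambda$ near it, and by analyticity $M$ is symmetric in $\{x_3=c\}$. The mirror image of a chord over $O$ then has midpoint above $\lambda$, which is impossible. The infimum is treated in the same way.
\end{proof}

We call a non-flat $M\in\cM$ a \emph{bigraph} over $\{x_3=0\}$ if
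\[
M=\{|x_3|=u(x),\ x\in\overline\Omega\},\qquad u\le C(1+|x|),
\]
where $u$ is smooth and positive in $\Omega$ and zero on $\de\Omega$, and $\RR^2\setminus\Omega$ is a locally finite union of disjoint compact convex sets. These sets are the \emph{holes}. A bigraph meets the plane orthogonally. Bigraphs over other planes are defined by rigid motion.

\begin{lemm}\label{lemm.bigraph}
Let $M\in\cM$ be non-flat and contained in $\{|x_3|\le C(1+|x|)\}$, together with its side $W$. If $J=0$ on all chords, then $M$ is a bigraph over a horizontal plane.
\end{lemm}

\begin{proof}
The horizontal plane through the midpoint of any chord is a plane of symmetry. There is only one such plane, since $M$ is not vertically periodic; let it be $\{x_3=0\}$. Then $N_3\ge0$ on the upper half of $M$, and $N_3>0$ there by the maximum principle. So the upper half is a graph over $\Omega=W\cap\{x_3=0\}$. Hopf's lemma for $N_3$ and minimality show that the components of $\RR^2\setminus\Omega$ are strictly convex.

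It remains to show that they are bounded. The measure $\dv(1_\Omega T(\nabla u))$ is arclength on $\de\Omega$. A tangent cone at infinity has the form $\{|x_3|=|\ell(x)|\}$ with $\ell$ linear. Under the corresponding rescalings, this measure converges to $2|T(\nabla\ell)|$ times arclength on $\{\ell=0\}$, or to zero if $\ell=0$. An unbounded component would converge to a ray, since the cone projects onto $\RR^2$. Its boundary would contribute twice the arclength of that ray. This is impossible because $|T|<1$.
\end{proof}

\subsection{Blow-up of the midpoint function}
In the next two statements we assume:
\begin{itemize}
\item[$(*)$] The non-flat surfaces $M_j\in\cM$ converge to the pair $\{|x_3|=|\ell(x)|\}$, where $\ell$ is affine and is either nonconstant or zero. Chords are taken in a fixed box over $D_3$, as above.
\end{itemize}
Put $\Lambda=|\nabla\ell|+1$. Call $x$ \emph{graphical} if, over a neighborhood of $x$, $M_j$ consists of exactly two graphs of slope less than $3\Lambda$. At graphical points $J_j=2a_j\nabla s_j$, where $a_j$ is a uniformly elliptic matrix, namely an average of $DT$.

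\begin{lemm}\label{lemm.local}
Assume $(*)$. There are $C$ and $\varrho_j\to0$ such that the following holds for large $j$. Every non-graphical $x\in D_2$ is the center of a disc $D_r(x)$, $r\le\varrho_j$, which carries a chord and satisfies
\begin{equation}\label{eq.local}
\osc_{D_{3r}(x)}s_j\le C\,\cE_j(D_{Cr}(x))^{1/2},\qquad r^2\le C\int_{M_j\text{ over }D_{Cr}(x)}|N'|^2 .
\end{equation}
\end{lemm}

\begin{proof}
It suffices to show that any sequence of non-graphical points $x_j$ has a subsequence satisfying \eqref{eq.local} with some $C$. If $\varrho_j\to0$ slowly enough, then all non-graphical points lie within $\varrho_j^2$ of $\{\ell=0\}$, and $(M_j-(x_j,0))/\varrho_j$ converges to $\{|x_3|=|\nabla\ell\cdot x|\}$.

Call $r$ \emph{good} if there is $c$ such that $\Theta_{M_j}((x_j,c),r)\ge3/2$ and the part of $M_j$ over $D_r(x_j)$ is nonempty and lies in $\{|x_3-c|\le2\Lambda r\}$. All $r\in[\varrho_j/2,1]$ are good. Very small radii are not good, since $M_j$ is embedded. Let $r_j$ be the smallest radius such that all $r\in[r_j,1]$ are good, and let $c_j$ be the corresponding height. Let $V$ be the limit of $(M_j-(x_j,c_j))/r_j$. The larger radii are good, so no part of the surface over a bounded disc escapes vertically, and $V\subset\{|x_3|\le C(1+|x|)\}$. There are three cases.

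\emph{Case I: $r_j^{-2}\cE_j(D_{Kr_j}(x_j))\not\to0$ for some $K$.} We have $\osc_{D_{3r_j}(x_j)}s_j\le12\Lambda r_j$, and $\cE_j$ is at most $2\int|N'|^2$. So \eqref{eq.local} holds with $r=r_j$.

In the other two cases the rescaled energy tends to zero on every disc.

\emph{Case II: $V$ is non-flat.} The convergence is smooth, so $J=0$ on the chords of $V$. By Lemma \ref{lemm.bigraph}, $V$ is a bigraph. Choose a Jordan curve which surrounds $D_3$ and misses the holes. Over a neighborhood of this curve, the rescaled surfaces consist of two smoothly converging graphs. Their midpoint functions solve linear elliptic equations with uniformly smooth coefficients. So their oscillation near the curve is at most a constant times the square root of the rescaled energy. Lemma \ref{lemm.chord}(3) gives the first inequality in \eqref{eq.local}. The second holds because $V$ is non-flat.

\emph{Case III: $V$ is flat.} Then $V$ is the sum of two planes of slope at most $2\Lambda$. They meet over the origin, since otherwise $x_j$ would be graphical. If $V$ is a double plane, it is horizontal, because $\sum J_j\to0$ after rescaling. If $V$ is transverse, it is a translate of $\{|x_3|=|\nabla\ell\cdot x|\}$, by Proposition \ref{prop.drift} applied to the scales $r_j$ and $\varrho_j$. In both situations all radii in $[r_j/2,r_j]$ are good for large $j$. This contradicts the choice of $r_j$.
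\end{proof}

\begin{prop}\label{prop.blowup}
Assume $(*)$, and let $\sigma_j>0$ satisfy $\osc_{D_3}s_j\le\sigma_j$. After subtracting constants, a subsequence of $s_j/\sigma_j$ converges uniformly over $D_1$ to a single-valued solution $s$ of
\begin{equation}\label{eq.linear}
\dv\big(DT(\nabla\ell)\nabla s\big)=0 .
\end{equation}
\end{prop}

\begin{proof}
Lemma \ref{lemm.chord}(2) and the area bound give $\cE_j(D_{5/2})\le C\sigma_j^2$. With $C$ as in Lemma \ref{lemm.local}, put
\[
\Gamma_j(x)=\sup\{r^{-1}\cE_j(D_r(x))^{1/2}:r\le(C+1)\varrho_j\}.
\]
The weak type maximal inequality gives, for $E\subset D_2$,
\begin{equation}\label{eq.kolm}
\int_E\Gamma_j\le C|E|^{1/2}\cE_j(E')^{1/2},
\end{equation}
where $E'$ is the $C\varrho_j$-neighborhood of $E$. At graphical points $|\nabla s_j|\le C\Gamma_j$. For the discs of Lemma \ref{lemm.local}, $\osc_{D_{3r}(x)}s_j\le Cr\inf_{D_r(x)}\Gamma_j$.

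Let $\gamma\subset D_2$ be a circle of radius much larger than $\varrho_j$. Cover its non-graphical points by finitely many of these discs, with overlap at most two on $\gamma$. If two of the discs meet, the triple of the larger contains the smaller, which carries a chord. So the oscillations can be added along $\gamma$. By Lemma \ref{lemm.chord}(3), the oscillation of $s_j$ inside $\gamma$ is at most $C\int_\gamma\Gamma_j$. Averaging over radii and using \eqref{eq.kolm}, we obtain
\[
\osc_{D_t(x)}s_j\le C\,\cE_j\big(D_{4t}(x)\setminus D_{t/2}(x)\big)^{1/2}
\]
for $x\in D_1$, fixed $t<1/4$ and large $j$. Among $m$ disjoint annuli, one has energy at most $C\sigma_j^2/m$. Hence $\osc_{D_t(x)}s_j\le C\sigma_j|\log t|^{-1/2}$ for large $j$. This gives uniform subconvergence to a continuous function $s$.

By Lemma \ref{lemm.chord}(1), it remains to show that $\sum J_j/\sigma_j$ converges weakly to $2DT(\nabla\ell)\nabla s$. We use
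\begin{equation}\label{eq.noconc}
\int_E\sum|J_j|\le C\sigma_j\area(M_j\text{ over }E)^{1/2}.
\end{equation}
If $\ell\ne0$, the convergence is smooth off the line $\{\ell=0\}$, and by \eqref{eq.noconc} nothing concentrates on that line. Also $s\in W^{1,2}$, since it is continuous and has finite energy off the line. This proves \eqref{eq.linear}.

Suppose $\ell=0$. The projection of the measure $|N'|^2d\!\area$ has mass tending to zero. Let $E_j\subset D_2$ be the set where its maximal function exceeds $\eps_j$, with $\eps_j\to0$ so slowly that $|E_j|\to0$. By \eqref{eq.local}, $E_j$ contains the discs of Lemma \ref{lemm.local} which meet $D_1$. So the points of $D_1\setminus E_j$ are graphical, with slopes $o(1)$, and $J_j=(2+o(1))\nabla s_j$ there. Since the area over $D_1$ tends to $2\pi$, the area over $D_1\cap E_j$ tends to zero. By \eqref{eq.noconc}, $E_j$ does not contribute to the limit of $\sum J_j/\sigma_j$. For $a,b\in D_1\setminus E_j$, the covering argument above gives
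\[
\Big|s_j(b)-s_j(a)-\int_{[a,b]\setminus E_j}ds_j\Big|\le C\int_{[a,b]\cap E_j}\Gamma_j .
\]
By \eqref{eq.kolm}, the average of the right side over translates of $[a,b]$ is $o(\sigma_j)$. Thus $1_{D_1\setminus E_j}\nabla s_j/\sigma_j$ converges weakly to $\nabla s$, and \eqref{eq.linear} follows.
\end{proof}

\begin{theo}\label{theo.sym}
Let $M\in\cM$ be non-flat.
\begin{enumerate}
\item If the tangent cones at infinity are double planes, then $M$ is a bigraph with $u=o(|x|)$.
\item Otherwise $M$ is a bigraph over each of two orthogonal planes, parallel to the planes bisecting its tangent cone.
\end{enumerate}
\end{theo}

\begin{proof}
\emph{Step 1: choice of a plane.} We first find surfaces $M_j$ similar to $M$ which converge to two distinct planes. In case (2) we take the blow-down sequence. In case (1), suppose that $M/R_j$ converges to a double horizontal plane. For $p\in(M/R_j)\cap B_1$, choose $t(p)$ with area ratio $3/2$ in $B_{t(p)}(p)$. By Vitali's covering lemma, for some such balls the mean of $|N'|^2$ tends to zero. Rescale these balls to unit size. By Lemma \ref{lemm.limit}(2), the limit consists of two distinct parallel planes.

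Choose coordinates so that the limit is $\{|x_3|=|\ell(x)|\}$, with $\ell$ affine and $\ell(0)=1$. In case (2), either bisecting plane may be taken to be horizontal. Let $W_j$ be the side of $M_j$ containing $0$. Consider the largest ball in $W_j$ tangent to the upper sheet at the point $p_j$ over $0$. It touches the lower sheet at a point $q_j\to(0,0,-1)$. The reflection exchanging $p_j$ and $q_j$ also exchanges their tangent planes. So, after rigid motions tending to the identity,
\begin{equation}\label{eq.second}
s_j(0)=0,\qquad\nabla s_j(0)=0 .
\end{equation}

\emph{Step 2: the larger scales.} If $r_j\to\infty$, then $M_j/r_j$ subconverges to a pair by Lemma \ref{lemm.limit}(3). By Proposition \ref{prop.drift}, this pair is either $\{|x_3|=|\nabla\ell\cdot x|\}$ or a non-horizontal double plane. Put $\Lambda'=|\nabla\ell|+2$. Let $\bar r_j\in(0,\infty]$ be the largest radius with
\[
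M_j\cap B_{\bar r_j}\subset\{|x_3|\le\Lambda'(1+|x|)\}.
\]
Then $\bar r_j\to\infty$. If $\bar r_j$ is finite, the limit at that scale is a double plane of slope $\Lambda'$. So for any fixed $K$ and large $j$, the inclusion holds in $B_{K\bar r_j}$ with $2\Lambda'$ in place of $\Lambda'$. We consider the chords lying in this region, and put $\sigma_j(r)=\osc_{D_r}s_j$ for $r\le\bar r_j$.

\emph{Step 3: $\sigma_j\equiv0$ for large $j$.} We use the scaling argument of \cite{Simon97}. Suppose that $\sigma_j\not\equiv0$. By \eqref{eq.second} and the linear height bound, $r^{-3/2}\sigma_j(r)$ is bounded for each $j$. Choose $r_j$ at which it is at least half its supremum. Then
\begin{equation}\label{eq.growth}
\sigma_j(tr_j)\le2t^{3/2}\sigma_j(r_j)\qquad(0<t\le\bar r_j/r_j).
\end{equation}
Put $\hat s_j(x)=s_j(r_jx)/\sigma_j(r_j)$.

If $M_j/r_j$ converges to a non-horizontal double plane, then $\hat s_j$ converges uniformly on $D_1$ to a nonzero linear function. This contradicts \eqref{eq.growth} for small $t$.

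Otherwise $\bar r_j/r_j\to\infty$, and $\hat s_j$ subconverges locally uniformly to an entire solution $s$ of \eqref{eq.linear}. When $M_j/r_j$ converges to a pair, this is Proposition \ref{prop.blowup}. When $r_j\to0$, or the limit consists of two parallel planes, it follows from elliptic estimates, because the slopes of the two sheets converge smoothly. Now $\osc_{D_1}s=1$ and $\osc_{D_t}s\le2t^{3/2}$ for all $t$. Letting $t\to\infty$ shows that $s$ is affine, and letting $t\to0$ shows that it is constant. This is again a contradiction.

So $\sigma_j\equiv0$, and by Step 2 this forces $\bar r_j=\infty$ for large $j$. By Lemma \ref{lemm.bigraph}, $M$ is a bigraph. In case (1), the tangent cones are symmetric and not vertical. Hence they are horizontal, and $u=o(|x|)$. In case (2), the plane obtained is parallel to a plane of symmetry of the tangent cone, and is almost parallel to the chosen bisector. So it is parallel to that bisector.
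\end{proof}

\section{Uniqueness of the Catenoid}\label{sec.cat}

\begin{theo}\label{theo.cat}
A bigraph with $u=o(|x|)$ is a catenoid.
\end{theo}

We first pass to an overdetermined problem in the plane, as in Traizet \cite{Traizet}. Extend the matrix $(I+\nabla u\otimes\nabla u)/\sqrt{1+|\nabla u|^2}$ by zero to the holes. Stationarity of $M$ under horizontal vector fields says that it is the Hessian of a convex function $\psi$ on $\RR^2$. Up to a rotation, the components of $\nabla\psi$ are the harmonic conjugates of $x_1$ and $x_2$. So $\nabla\psi$ is continuous, and it is constant on each hole.

Lewy's map $z=x+\nabla\psi(x)$ is therefore an expanding homeomorphism of $\RR^2$ which translates each hole. It is a conformal coordinate on the graph, and $|\nabla_zu|=|\nabla u|/(1+\sqrt{1+|\nabla u|^2})$.

From now on $u$ is a function of $z\in\CC$, extended by zero to the union $\cK$ of the translated holes $K_i$. It is harmonic off $\cK$, we have $|\nabla u|=1$ on $\de\cK$, and $u=o(|z|)$. Assume $0\notin\cK$. Put
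\[
G=2\de u,\qquad \nu=\Delta u=\text{arclength on }\de\cK,\qquad H(R)=\sup_{D_R}u .
\]
Then $\nu(D_R)\le CH(2R)$. On $\de\cK$ we have $G^2dz=-d\bar z$, so Stokes' theorem gives
\begin{equation}\label{eq.stress}
\int G^2\,\bar\de\xi=-\int_{\cK}\de\xi\qquad(\xi\in C_c^\infty).
\end{equation}
On a disc containing the support of $\xi$, write $G=G_0+\frac1{2\pi}\int\frac{d\nu(\zeta)}{z-\zeta}$, where $G_0$ is holomorphic and $\nu$ is restricted to the disc. Then \eqref{eq.stress} becomes
\begin{equation}\label{eq.force}
\int\xi G_0\,d\nu+\frac1{4\pi}\iint\frac{\xi(z)-\xi(\zeta)}{z-\zeta}\,d\nu\,d\nu=\int_\cK\de\xi .
\end{equation}

\begin{lemm}\label{lemm.slow}
$H(R)\le CR^{1/4}$ for $R\ge1$.
\end{lemm}

\begin{proof}
Define
\[
q(r)=\frac1{2\pi}\int_0^{2\pi}\big(G^2+e^{-2i\vartheta}1_\cK\big)(re^{i\vartheta})\,d\vartheta .
\]
Taking $\xi=\chi(|z|)/z$ in \eqref{eq.stress}, we see that $q$ agrees almost everywhere with a locally Lipschitz function, still called $q$, with
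\begin{equation}\label{eq.q}
q'(r)=-\frac1{\pi r}\int_0^{2\pi}e^{-2i\vartheta}1_\cK(re^{i\vartheta})\,d\vartheta .
\end{equation}
By the Caccioppoli and isoperimetric inequalities, $\int_{D_R}|G|^2+|\cK\cap D_R|\le CH(2R)^2=o(R^2)$. So $\liminf_{r\to\infty}|q(r)|=0$.

Suppose that the lemma fails. Let $R_j$ maximize $H(R)/(R^{1/4}+R/j)$ on $[1,\infty)$; these radii are P\'olya peaks. Then $R_j\to\infty$ and $\eps_j=H(R_j)/R_j\to0$. For any $r_j\ge R_j$, the subharmonic functions $v_j(z)=u(r_jz)/(\eps_jr_j)$ subconverge in $L^1_{loc}$ to a subharmonic function $v$ with
\[
0\le v\le\max(|z|^{1/4},|z|).
\]
If $r_j=R_j$, then $v\ne0$ by Hartogs' lemma. Put $\nu_j=\Delta v_j$.

\emph{Step 1: the limit.} The measure $\Delta v$ has no atoms, because $v\ge0$. The rescaled holes which meet a given disc have perimeter $O(\eps_j)$, and hence $o(\eps_j)$, as there are no atoms. So their total area is $o(\eps_j^2)$.

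Next, $(\de v_j)^2\to(\de v)^2$ as distributions, by Delort's argument \cite{Delort}. Indeed, when $(\de v_j)^2$ is paired with a test function, the part quadratic in $\nu_j$ has a bounded kernel which is continuous off the diagonal, and $\Delta v\otimes\Delta v$ gives no mass to the diagonal. By \eqref{eq.stress}, $(\de v)^2$ is entire. It is constant by the Caccioppoli inequality and the growth of $v$. So $v$ is a convex function of one variable whose slope has constant modulus. As $v\ge0=v(0)$,
\[
v=a\,|\Im(e^{-i\vartheta_0}z)|
\]
for some $a\ge0$ and $\vartheta_0$. By \eqref{eq.q}, $q$ varies by $o(\eps_j^2)$ on $[r_j,2r_j]$. Therefore
\begin{equation}\label{eq.qlim}
q(r_j)/\eps_j^2\to(2\de v)^2=-a^2e^{-2i\vartheta_0}.
\end{equation}

\emph{Step 2: if $a>0$, the rescaled holes accumulate only on $\{v=0\}$.} Take a disc $D_{2\rho}(z_0)\Subset\{v>0\}$. Let $D^k$ be the concentric disc of radius $\rho(1+2^{-k})$, and $m_k=\nu_j(D^k)$. Then $m_0\to0$. Apply the rescaled form of \eqref{eq.force} in $D^0$. The holomorphic part $G_0$ converges on $D^1$ to a nonzero constant. For $k\ge1$, take a cutoff $\xi\ge0$ supported in $D^k$ and equal to $1$ on $D^{k+1}$. By the relative isoperimetric inequality, the right side is at most $C2^km_k^2$. In the double integral, we divide the range of one variable into the shells $D^i\setminus D^{i+1}$, $i<k-1$, and the disc $D^{k-1}$. This gives
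\[
m_{k+1}\le Cm_k\sum_{i<k}2^im_i .
\]
When $m_0$ is small, induction yields $m_k\le4^{1-k}m_0$. So $\nu_j(D_\rho(z_0))=0$ for large $j$.

\emph{Step 3.} Let $R_j'>R_j$ be the first radius with $|q(R_j')|=|q(R_j)|/2$. For any $r_j\in[R_j,R_j']$, we have $a>0$ by \eqref{eq.qlim}. By Step 2, $e^{-2i\vartheta}=e^{-2i\vartheta_0}+o(1)$ on $\cK\cap\de D_{r_j}$. So \eqref{eq.q} and \eqref{eq.qlim} give $\Re(\bar qq')\ge0$ on $[R_j,R_j']$ for large $j$. Thus $|q|$ does not decrease on this interval, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo.cat}]
By Lemma \ref{lemm.slow}, $\nu(D_R)\le CR^{1/4}$ for $R\ge1$, and $u$ has order less than one. So $G=\frac1{2\pi}\int_\CC\frac{d\nu(\zeta)}{z-\zeta}$, and \eqref{eq.force} holds on $\CC$ with $G_0=0$.

We claim that no line disjoint from $\cK$ separates two holes. Suppose that $\{\Re z=t\}$ is such a line. Take $\xi=1_{\{\Re z>t\}}\chi(z/R)$ near $\cK$, where $\chi\ge0$ is a standard cutoff. The right side of \eqref{eq.force} is $O(R^{-1/2})$, and so is the contribution of the couples $z,\zeta$ on the same side of the line. The couples on opposite sides contribute a positive real part, which is bounded below as $R\to\infty$. This proves the claim.

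Choose $z_i\in K_i$ and let $d_i$ be the diameter of $K_i$. The bound on $\nu$ gives $\sum d_i/|z_i|<\infty$. Suppose that there are infinitely many holes, and take $K_m$ with $R=|z_m|$ large. Consider the lines $\{z\cdot e=t\}$ with $t\in[R/4,R/2]$ and $e$ within the angle $\pi/6$ of $z_m/R$. All of them separate $K_1$ from $K_m$, and they have measure comparable to $R$ in the variables $(e,t)$. Those which meet $K_i$ have measure at most $CRd_i/|z_i|$, and there are none unless $|z_i|\ge R/5$. These measures add up to $o(R)$, which contradicts the claim.

So there are finitely many holes. Taking $\xi=z$ near $\cK$ in \eqref{eq.force} gives $\nu(\CC)^2=4\pi|\cK|$. By the isoperimetric inequality, $\cK$ is a single disc. Thus $M$ meets a plane orthogonally along a circle. By uniqueness in Bj\"orling's problem, $M$ is a catenoid.
\end{proof}

\section{Uniqueness of Scherk's Surfaces}\label{sec.scherk}

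In this section $M\in\cM$ is a bigraph over both $\{x_2=0\}$ and $\{x_3=0\}$, with tangent cone $\{|x_3|\cos\theta=|x_2|\sin\theta\}$, where $0<\theta<\pi/2$.

The two sides of $M$ have the forms $\{|x_3|<u(x_1,x_2)\}$ and $\{|x_2|<\tilde u(x_1,x_3)\}$. So every hole, in either plane, is symmetric about the $x_1$-axis. The surface crosses this axis orthogonally at points $t_j$, $j\in\ZZ$, listed in increasing order. The intervals between them are bounded, and lie alternately in holes of the two planes.

Let $Q=M\cap\{x_2,x_3\ge0\}$. The function $x_1$ satisfies the Neumann condition on $\de Q$, so it has a harmonic conjugate $y$ vanishing on $\de Q$. Each slice $Q\cap\{x_1=t\}$ is a single arc, along which $x_2$ and $x_3$ increase. With the right orientation, $dy=|\nabla x_1|\,ds$ along this arc, and $|\nabla x_1|\to1$ at infinity. Hence $\zeta=x_1+iy$ maps $Q$ homeomorphically onto $\overline\HH$, conformally in the interior.

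Write $x_2=\Im k_2$ and $x_3=\Im k_3$, with $k_2,k_3$ holomorphic in $\HH$. Then
\begin{equation}\label{eq.conf}
k_2'^2+k_3'^2=1,\qquad\Re k_2'>0,\quad\Re k_3'>0 .
\end{equation}
On alternate intervals $(t_j,t_{j+1})$, the function $x_3$ vanishes, $k_3'$ is real and $k_2'$ is imaginary. On the other intervals the roles are exchanged.

\begin{lemm}\label{lemm.bounded}
There is $C$ with $C^{-1}\le t_{j+1}-t_j\le C$ for all $j$. The functions $w_2=x_2-y\cos\theta$ and $w_3=x_3-y\sin\theta$ are bounded.
\end{lemm}

\begin{proof}
Along vertical lines, $x_2/y\to\cos\theta$ and $x_3/y\to\sin\theta$. By the Herglotz representation, $w_2$ and $w_3$ are the Poisson integrals of their boundary values, and are positive. Put
\[
w=w_2\cos\theta+w_3\sin\theta,\qquad a=k_2'\cos\theta+k_3'\sin\theta,\qquad b=k_3'\cos\theta-k_2'\sin\theta .
\]
Then $a^2+b^2=1$ and $\Re a>0$, so $|\nabla w|=|a-1|\le|b|^2$. The gradient estimate for positive harmonic functions gives $|b|\le|\nabla w_2|+|\nabla w_3|\le Cw/y$. Therefore
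\[
|\nabla(1/w)|\le Cy^{-2}.
\]
It follows that $|1/w-c|\le C/y$ on $\HH$ for a constant $c\ge0$. Since $w(iy)=o(y)$, we have $c>0$. So $w\to1/c$ uniformly as $y\to\infty$. In particular, the integrals of $w$ over unit intervals of $\RR$ are bounded.

Consider an interval of length $L>1$ on which $x_3=0$. There $k_3'\ge1$ by \eqref{eq.conf}. At its midpoint, the Poisson formula gives $k_3'=\sin\theta+\de_yw_3\le\sin\theta+C/L$. So $L$ is bounded. The other intervals are treated in the same way.

Suppose that $t_{j+1}-t_j\to0$ along a sequence of indices. The limit of $M-(t_j,0,0)$ cannot be smooth with multiplicity one at $0$, since it would be orthogonal to the axis there. So it is a pair of planes through $0$. By Proposition \ref{prop.drift}, it is the tangent cone of $M$. On the wing in $Q$, the difference between $y$ and the distance to the axis then has gradient tending to zero. The difference itself tends to zero: by the coarea formula, the mean over $t_j<x_1<t_j+1$ of $y$ at distance $R$ from the axis is the integral of $|\nabla x_1|^2$ over the corresponding part of $Q$, and this integral tends to $R$. Hence $w(t_j+iR)\to0$ for every $R>0$, contrary to the uniform convergence $w\to1/c$.

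Finally, the holes are convex, so $w$ is concave on each interval $(t_j,t_{j+1})$. Its integral there is bounded and the length is bounded below. So $w$ is bounded on $\RR$, and hence on $\HH$.
\end{proof}

Call a sequence $t=(t_j)_{j\in\ZZ}$ \emph{admissible} if $C^{-1}\le t_{j+1}-t_j\le C$. The intervals $(t_{2i},t_{2i+1})$ are its \emph{gaps}, and $Z$ is their complement in $\RR$. In Appendix \ref{app.B} we prove the following.

\begin{prop}\label{prop.infinite}
For admissible $t$, there is a unique continuous function $g$ on $\CC$ which is harmonic off $Z$, vanishes on $Z$, and has $g-|y|$ bounded. Let $r_j(t)$ be the residue at $t_j$ of the meromorphic function $(g_y+ig_x)^2$.

If $t,t'$ are admissible and $p=t'-t$ is bounded, then $r(t')-r(t)=Hp$. Here $H$ is a symmetric matrix which is positive semidefinite on finitely supported sequences, and
\begin{equation}\label{eq.tail}
\sum_{k:\,|k-j|\ge L}|H_{jk}|\le\frac C{1+L}\qquad(j\in\ZZ,\ L\ge0).
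\end{equation}
\end{prop}

\begin{theo}\label{theo.scherk}
$M$ is a singly periodic Scherk surface.
\end{theo}

\begin{proof}
Number the $t_j$ so that $x_3>0$ on the gaps. By Lemma \ref{lemm.bounded}, the even extension of $x_3$ is $g\sin\theta$. So $k_3'^2$ has residue $r_j(t)\sin^2\theta$ at $t_j$. Let $\tilde r_j$ be defined in the same way, with the complementary intervals as gaps. By \eqref{eq.conf},
\[
r_j(t)\sin^2\theta+\tilde r_j(t)\cos^2\theta=0\qquad(j\in\ZZ).
\]
The shifted sequence $t_j'=t_{j+2}$ satisfies the same equations, and $p=t'-t$ is bounded. Let $H$ and $\tilde H$ be the matrices of Proposition \ref{prop.infinite} for $r$ and $\tilde r$. Then $B=H\sin^2\theta+\tilde H\cos^2\theta$ satisfies $Bp=0$.

We use a logarithmic cutoff, as in the Liouville theorem of \cite{BCN}. Let $\eta_j=(1-\log(1+|j|)/\log m)_+$. Since $Bp=0$,
\[
\langle B(\eta p),\eta p\rangle=-\frac12\sum_{j,k}B_{jk}p_jp_k(\eta_j-\eta_k)^2 .
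\]
By symmetry it is enough to estimate the terms with $|j|\le|k|$. These vanish unless $|j|\le m$, and
\[
|\eta_j-\eta_k|\le\frac1{\log m}\log\Big(1+\frac{|j-k|}{1+|j|}\Big).
\]
By \eqref{eq.tail}, the sum over $k$ is at most $C(1+|j|)^{-1}(\log m)^{-2}$. So the whole sum is $O(1/\log m)$. As $H$ and $\tilde H$ are both semidefinite, $\langle H(\eta p),\eta p\rangle\to0$. By the Cauchy--Schwarz inequality, each entry of $H(\eta p)$ tends to zero. Hence $Hp=0$, that is,
\begin{equation}\label{eq.res}
r_{j+2}(t)=r_j(t)\qquad(j\in\ZZ).
\end{equation}

Put $f=(k_2'+ik_3')^2$. By \eqref{eq.conf}, $f$ maps $\HH$ to $\HH$, and $4k_3'^2=2-f-1/f$. It is real between the points $t_j$. So $f$ extends meromorphically to $\CC$, and the $t_j$ are alternately its zeros and poles, all simple. By \eqref{eq.res}, $f$ has the same residue $-1/\alpha$ at all poles and the same derivative $\beta$ at all zeros. Therefore
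\[
F=(f'-\alpha f^2-\beta)/f
\]
is entire. Since $w_2$ and $w_3$ are bounded, $f\to e^{2i\theta}$ uniformly as $y\to\infty$. The Schwarz--Pick lemma then gives $|F|\le C(1+1/|y|)$. By the mean value inequality for $|F|^{1/2}$, the function $F$ is bounded, so it is a real constant. Letting $y\to\infty$, we obtain
\[
f'=\alpha(f-e^{2i\theta})(f-e^{-2i\theta}).
\]
Thus $\theta$ determines $f$ up to a real translation and a dilation of $\zeta$. It therefore determines $M$ up to a similarity. Scherk's surface with this tangent cone satisfies the hypotheses of this section, by Theorem \ref{theo.sym}. So $M$ is that surface.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo.main}]
Suppose that $M$ is not a plane. By Lemma \ref{lemm.limit}(1), its density at infinity is $2$. A point of self-intersection would make $M$ a cone by \eqref{eq.mono}, and hence flat. So $M\in\cM$. If the tangent cones at infinity are double planes, then $M$ is a catenoid by Theorems \ref{theo.sym} and \ref{theo.cat}. Otherwise $M$ is a Scherk surface by Theorems \ref{theo.sym} and \ref{theo.scherk}.
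\end{proof}

\appendix

\section{Calculations for Comb Maps}\label{app.A}

Let $t_1<\dots<t_{2n}$ be the endpoints of $n$ gaps $(a_i,b_i)$, and let $Z$ be the complement of the gaps in $\RR$. We recall the associated Schwarz--Christoffel map; see \cite{EY}. There are unique points $c_i\in(a_i,b_i)$, depending smoothly on $t$, such that
\[
\omega(z)=\prod_{i=1}^n\frac{z-c_i}{\sqrt{(z-a_i)(z-b_i)}}
\]
has integral zero over each gap. The primitive $k=z-E/z+O(z^{-2})$ of $\omega$ is single-valued off the closed gaps. It maps $\HH$ onto $\HH$ minus $n$ vertical slits. The function $g=\Im k$ vanishes on $Z$, and $\Re k$ is a constant $\kappa_i$ on the $i$th gap. We have
\[
\omega^2=1+\sum_j\frac{r_j}{z-t_j}.
\]

\begin{prop}\label{prop.convex}
We have $r_j=\de E/\de t_j$, and $E$ is a convex function of $t$.
\end{prop}

\begin{proof}
Fix a direction $\dot t$. A dot denotes the derivative in this direction at fixed $z$. Put
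\[
R=\sum_j\frac{r_j\dot t_j}{z-t_j},\qquad\tilde R=\sum_j\frac{\dot r_j}{z-t_j},\qquad\text{so that}\quad2\omega\dot\omega=\tilde R-R' .
\]
Near $[a_i,b_i]$, the function $k-\kappa_i$ is $\sqrt{(z-a_i)(z-b_i)}$ times a real holomorphic function. So $Y_i=(\dot\kappa_i-\dot k)/\omega$ is real and meromorphic there. Its only possible pole is a simple one at $c_i$, and $Y_i(t_j)=\dot t_j$ at the two endpoints. Hence $S_i=R-Y_i\omega^2$ is real and holomorphic near $[a_i,b_i]$. From $\dot\omega=-(Y_i\omega)'$ we get
\begin{equation}\label{eq.local.id}
\tilde R=S_i'-Y_i'\omega^2,\qquad\dot k\,\omega+R=\dot\kappa_i\omega+S_i .
\end{equation}
By the second identity, $\dot k\omega+R$ has no period around any gap. So it has no residue at infinity, which means $\dot E=\sum r_j\dot t_j$. It also has a primitive $U$ which is real on $Z$ and vanishes at infinity.

\emph{Step 1: residues.} The rational function $R\tilde R/\omega^2$ is $O(z^{-2})$, and has residue $\dot r_j\dot t_j$ at $t_j$. Its other poles are the $c_i$. Near $c_i$, by \eqref{eq.local.id},
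\[
\frac{R\tilde R}{\omega^2}=\frac{S_iS_i'}{\omega^2}+Y_iS_i'-S_iY_i'-Y_iY_i'\omega^2 .
\]
Let $\beta_i=\Res_{c_i}Y_i$ and $\rho_i=\Res_{c_i}(S_i'/\omega^2)$, and write $\omega^2=-\gamma_i^2(z-c_i)^2+\cdots$ with $\gamma_i>0$. The residue at $c_i$ is
\[
S_i(c_i)\rho_i-\gamma_i^{-2}S_i'(c_i)^2+2\beta_iS_i'(c_i)-\beta_i^2\gamma_i^2 .
\]
The residue theorem gives
\begin{equation}\label{eq.hess}
\sum_j\dot r_j\dot t_j=\sum_i\Big(\beta_i\gamma_i-\frac{S_i'(c_i)}{\gamma_i}\Big)^2-\sum_iS_i(c_i)\rho_i .
\end{equation}

\emph{Step 2: the last sum is nonpositive.} For $F$ holomorphic in $\HH$, put
\[
\cL F=\Re\frac{F'}\omega-\frac{\Im F}g .
\]
In the coordinate $k$, this is $h_\eta-h/\eta$, where $h=\Im F$ and $\eta=\Im k$. Differentiating, we find
\begin{equation}\label{eq.liouville}
\Delta(\cL F)=2|\omega|^2g^{-2}\cL F .
\end{equation}
Let $v=\cL z$ and $f=\cL U$. Since $\cL k=0$, \eqref{eq.local.id} shows that $f=\cL F_i$ near the $i$th gap, where $F_i$ is a real primitive of $S_i$.

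Both $v$ and $f$ vanish on $\RR\cup\{\infty\}$, except at the points $c_i$. On $Z$ this is l'H\^opital's rule, and on the gaps it holds because $\omega$ is imaginary there. Away from the $c_i$, both functions are smooth up to the boundary, if we use the coordinate $k$ at the $t_j$ and $1/k$ at infinity. With $\varsigma=|z-c_i|$, Taylor expansion at $c_i$ gives
\begin{equation}\label{eq.expand}
v=\frac y{\gamma_i\varsigma^2}+O(y),\qquad f-S_i(c_i)v=\frac{\gamma_i\rho_i}2\,y+O(y\varsigma),
\end{equation}
with smooth remainders.

By \eqref{eq.liouville} and the maximum principle, $v>0$ and $|f|\le Cv$ in $\HH$. The bounded function $\lambda=f/v$ satisfies $\dv(v^2\nabla\lambda)=0$. Multiply by $\lambda$ and integrate over $\HH$ minus small half-discs about the $c_i$. Since $v^2\nabla\lambda=v\nabla f-f\nabla v$, only the semicircles give boundary terms. On the $i$th semicircle, \eqref{eq.expand} shows that $\lambda\to S_i(c_i)$ and $\int v^2\de_\varsigma\lambda\to\pi\rho_i/2$. Therefore
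\[
-\sum_iS_i(c_i)\rho_i=\frac2\pi\int_\HH v^2|\nabla\lambda|^2\ge0 .
\]
With \eqref{eq.hess}, this shows that the Hessian of $E$ is positive semidefinite.
\end{proof}

\section{Passage to Infinitely Many Gaps}\label{app.B}

\begin{proof}[Proof of Proposition \ref{prop.infinite}]
First keep only the gaps with $|i|\le n$. Let $Z$, $g$ and $r_j$ be as in Appendix \ref{app.A}, with $g$ extended evenly to $\CC$. All constants below depend only on the bounds for $t_{j+1}-t_j$.

\emph{Step 1: uniform bounds.} Let $m=\sup_\RR g$, so that $|y|\le g\le|y|+m$. In a disc of fixed radius $C$ centered in a gap, $Z$ has harmonic measure at least $c>0$ at the center. So $m\le(1-c)(m+C)$, and $m$ is bounded. Comparison in a slit disc about $t_j$ gives $|r_j|\le C$.

As $n\to\infty$, the functions $g$ increase to a function with the required properties, and the residues converge. If $m$ is instead the supremum of the absolute difference of two such functions, the same argument gives $m\le(1-c)m$. This proves uniqueness.

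\emph{Step 2: decay of the Hessian.} The function $g$ increases when a gap is enlarged. So $\phi_k=|\de g/\de t_k|$ is harmonic off $Z$. It vanishes on $Z\setminus\{t_k\}$ and at infinity. If $t_k$ is an endpoint of $(a_i,b_i)$, then up to a term vanishing at $t_k$, $\phi_k$ is a bounded multiple of
\[
\psi_i=\big|\Im\big((z-a_i)(z-b_i)\big)^{-1/2}\big| .
\]
The function $\psi_i$ is harmonic across the $i$th gap. On the $l$th gap, its one-sided derivative in $y$ is at most $C|i-l|^{-2}$. The one-sided derivative of $g-|y|$ is $-1$ on every gap. So the maximum principle gives
\[
\sum_k\phi_k\le C\sum_i\psi_i+C'(g-|y|).
\]
Thus $\sum_k\phi_k\le C$ at the points whose distance from all the $t_k$ is bounded below.

Given $j$ and $L\ge1$, choose $\rho$ comparable to $L$ so that $\de D_\rho(t_j)$ consists of such points and the $t_k$ with $|k-j|\ge L$ lie outside this circle. The function
\[
2g/\rho+\Re(z-t_j)^2/\rho^2
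\]
is harmonic off $Z$, nonnegative on $Z$, and at least $1$ on the circle. So a fixed multiple of it bounds $\sum_{|k-j|\ge L}\phi_k$ in the disc. Divide by $g$ and let $z\to t_j$ along the gap. There $g^2\sim4|r_j||z-t_j|$, so $\phi_k/g\to|\de r_j/\de t_k|/2|r_j|$. We obtain
\[
\sum_{|k-j|\ge L}\Big|\frac{\de r_j}{\de t_k}\Big|\le\frac CL .
\]
By translation invariance $\sum_k\de r_j/\de t_k=0$, so the diagonal entries are bounded as well.

\emph{Step 3: the limit.} The sequences $t+sp$, $0\le s\le1$, are uniformly admissible. Let $H^n$ be the integral over $s$ of the matrices $(\de r_j/\de t_k)$ for their truncations. By Proposition \ref{prop.convex}, $H^n$ is symmetric and positive semidefinite. By Step 2, it satisfies \eqref{eq.tail} uniformly in $n$. Moreover $H^np$ is the difference of the residues for the truncations of $t'$ and $t$. Take an entrywise convergent subsequence. By \eqref{eq.tail} and Step 1, its limit $H$ satisfies $Hp=r(t')-r(t)$.
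\end{proof}

\end{document}
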